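\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[left=3.1cm,right=3.1cm,top=3.2cm,bottom=3.2cm]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Rek}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\d{\,\mathrm{d}}
\def\K{\mathcal{K}}
\def\P{\mathcal{P}}
\def\D{\mathcal{D}}
\def\la{\langle}
\def\ra{\rangle}

\title{\bf Uniqueness and nondegeneracy for nonlinear Schr\"odinger equations with anisotropic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove uniqueness and nondegeneracy of positive solutions of
\[
-\Delta u+(V(x)+\lambda)u=u^p,\qquad u\in H^1_0(\Omega),
\]
for a class of potentials and domains without radial symmetry. The class contains all anisotropic harmonic traps in $\R^N$, traps with one or two unconfined directions, and all boxes and products of balls. For $N\le4$ the result holds for every subcritical exponent and every admissible frequency. For $N\ge5$ it holds if $\lambda\ge0$, or $p\le1+4/N$, or $p\ge2$. In particular, Dancer's uniqueness conjecture for the Lane--Emden equation is true for boxes and products of balls in every dimension. For $p<1+4/N$, and for $p=1+4/N$ in a fully confining harmonic trap, we also show that the mass increases strictly with the frequency. The proofs replace the shooting method by an ordering preserved by the parabolic flow, and combine it with the FKG inequality and the Pohozaev identity.
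\end{abstract}

\noindent{\bf Keywords:} Uniqueness and nondegeneracy; Anisotropic potentials; Partial confinement; Lane--Emden equation; Correlation inequalities

\medskip\noindent{\bf AMS} Subject Classification: 35A02, 35J61, 35K58, 35Q55, 60E15.

\section{Introduction}

This paper is concerned with the problem
\begin{equation}\label{P}
-\Delta u+(V(x)+\lambda)u=u^p,\quad u>0\quad\text{in }\Omega,\qquad u\in H^1_0(\Omega),
\end{equation}
where $\Omega\subset\R^N$, $N\ge2$, $1<p<2^*-1$ and $2^*=2N/(N-2)^+$. Its solutions are the profiles of standing waves $e^{i\lambda t}u(x)$ of
\[
i\partial_t\Phi=-\Delta\Phi+V(x)\Phi-|\Phi|^{p-1}\Phi .
\]
For $p=3$ and $V=\sum\omega_i^2x_i^2$ this is the Gross--Pitaevskii equation of an attractive Bose--Einstein condensate. The frequencies $\omega_i$ of a trap are in general different, and some may vanish.

In the radial case uniqueness is well understood. Kwong \cite{Kwong} treated constant potentials. Radial potentials were studied by Kabeya--Tanaka \cite{KT}, Hirose--Ohta \cite{HO1,HO2}, Byeon--Oshita \cite{BO} and Shioji--Watanabe \cite{SW}. Zhang--Zhang \cite{ZZ} adapted the method of \cite{KT,BO} to the logarithmic equation with singular and repulsive potentials, and to \eqref{P} with $V$ a power of $|x|$. That method uses shooting to produce two solutions whose graphs cross once, and then excludes such a pair by a Pohozaev function. Both steps are arguments about ordinary differential equations.

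For anisotropic traps, uniqueness has been known, as far as we are aware, only in perturbative regimes. Examples are small or large frequency \cite{FO}, mass close to the critical one \cite{GLW}, and strong partial confinement \cite{HJ}. See also \cite{GS,BBJV} for the existence and qualitative properties of solutions with prescribed mass.

The situation is similar for $V=0$ on nonradial domains. Dancer \cite{Dancer} proved uniqueness for $-\Delta u=u^p$ on planar domains that are symmetric and convex in two orthogonal directions (see also \cite{DGP}), and conjectured it for convex domains. After Lin's work \cite{Lin} on ground states, the planar conjecture was recently proved by Chen--Luo--Peng--Zhong--Zhou \cite{CLPZZ} and by Bartolucci--Cosentino--Dutta--Thizy \cite{BCDT}. Those proofs are two-dimensional. For $N\ge3$ we know of no published result covering all subcritical exponents even in a cube; exponents close to $1$ or to $2^*-1$ are treated in \cite{DGP,Grossi}.

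To state our results, write $\R^N=\R^{n_1}\times\dots\times\R^{n_k}$, $x=(x^1,\dots,x^k)$ and $r_i=|x^i|$. Let
\[
\Omega=\{x: r_i<R_i,\ i=1,\dots,k\},\qquad R_i\in(0,+\infty].
\]
A function of $r=(r_1,\dots,r_k)\in Q:=\prod_i(0,R_i)$ is called \emph{block-radial}. It is \emph{increasing} (\emph{decreasing}) if it is nondecreasing (nonincreasing) in each $r_i$. It is \emph{supermodular} if
\[
f(r\vee s)+f(r\wedge s)\ge f(r)+f(s),
\]
where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum. For smooth $f$ this means $\partial_{r_i}\partial_{r_j}f\ge0$ for $i\ne j$. A nonnegative $f$ is \emph{log-supermodular} if $f(r\vee s)f(r\wedge s)\ge f(r)f(s)$. We assume
\begin{itemize}
\item[(V1)] $V\in C(\overline\Omega)$ is block-radial and increasing, $V(0)=0$, and $-V$ is supermodular.
\item[(V2)] Each $\partial_{r_i}V$ exists and is continuous where $r_i>0$. Moreover, $x\cdot\nabla V\le C(1+V)$, and $2V+x\cdot\nabla V$ is increasing.
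\item[(V3)] Either (a) $V(x)\to\infty$ as $|x|\to\infty$ in $\Omega$ (no condition if $\Omega$ is bounded); or (b) $k\ge2$, $n_1\le2$, $R_1=\infty$, $V$ does not depend on $x^1$, and (a) holds in the variables $x^2,\dots,x^k$.
\end{itemize}
In case (b) we call $x^1$ the \emph{free block}. Solutions are taken in
\[
X=\Big\{f\in H^1_0(\Omega):\int_\Omega Vf^2<\infty\Big\}.
\]
Let $\lambda_1>0$ be the bottom of the spectrum of $-\Delta+V$ with Dirichlet conditions. A \emph{ground state} is a solution that minimizes $\int(|\nabla f|^2+(V+\lambda)f^2)/\|f\|_{p+1}^2$ over $X\setminus\{0\}$. Our main result is the following.

\begin{Thm}\label{T1}
Assume (V1)--(V3), $1<p<2^*-1$, $\lambda>-\lambda_1$, and one of the conditions
\[
{\rm(i)}\ \lambda\ge0,\qquad {\rm(ii)}\ p\le1+\tfrac4N,\qquad {\rm(iii)}\ p\ge2 .
\]
Then \eqref{P} has exactly one solution $u\in X$, up to translations in the free block. It is a ground state and it is nondegenerate: the kernel of $-\Delta+V+\lambda-pu^{p-1}$ in $X$ is trivial in case (a), and is spanned by the derivatives of $u$ along the free block in case (b).
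\end{Thm}

If $N\le4$, then (ii) or (iii) always holds. We single out two special cases.

\begin{Cor}
Let $\omega_1,\dots,\omega_N\ge0$ be not all zero, and suppose at most two of them vanish. Let $1<p<2^*-1$ and $\lambda>-\sum\omega_i$. If $N\ge5$, assume also (i), (ii) or (iii). Then
\[
-\Delta u+\Big(\sum_{i=1}^N\omega_i^2x_i^2+\lambda\Big)u=u^p\quad\text{in }\R^N
\]
has exactly one positive solution in $X$, up to translations in the unconfined directions, and this solution is nondegenerate.
\end{Cor}

\begin{Cor}
Let $\Omega\subset\R^N$ be a box or, more generally, a product of balls. For all $N\ge2$, $\lambda\ge0$ and $1<p<2^*-1$, the Dirichlet problem for $-\Delta u+\lambda u=u^p$ has exactly one positive solution, and this solution is nondegenerate.
\end{Cor}

Our second theorem describes how the mass of the solution $u_\lambda$ depends on the frequency.

\begin{Thm}\label{T2}
Assume (V1)--(V3) and $1<p\le1+4/N$. If $p=1+4/N$, assume also that $2V+x\cdot\nabla V$ is $C^1$ in $Q$ with positive partial derivatives. Then
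\[
\frac{\mathrm d}{\mathrm d\lambda}\int_\Omega u_\lambda^2>0\qquad\text{for all }\lambda>-\lambda_1 .
\]
\end{Thm}

\begin{Rek}
\begin{itemize}
\item[\rm(1)] Besides harmonic traps, the hypotheses allow $\sum a_ir_i^{s_i}$ with $a_i,s_i>0$, as well as $|Ax|^s$ with $0<s\le2$ and $\log(1+|Ax|^2)$, for any invertible matrix $A$ (after a rotation). Thus we cover anisotropic versions of the power-law equation in \cite{ZZ} with these exponents $s$.
\item[\rm(2)] Theorem \ref{T2} gives the slope condition of \cite{GSS} at every frequency. It also shows that a solution is determined by its mass. In particular, in any fully confining planar harmonic trap, the minimizer of the attractive Gross--Pitaevskii energy studied in \cite{GS} is unique up to a phase for every subcritical coupling constant.
\item[\rm(3)] We do not settle the range $N\ge5$, $\lambda<0$, $1+4/N<p<2$. Dancer's conjecture for general convex domains with $N\ge3$ is also not settled here, since our method uses the product structure of $\Omega$.
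\end{itemize}
\end{Rek}

The proof follows the two steps of \cite{KT,BO,ZZ}, with a new argument for each. Let $v$ be a log-supermodular solution, and let $\psi_v$ be the principal eigenfunction of its linearization. The condition that two graphs cross once is replaced by the condition that $(u-v)/\psi_v$ is decreasing. The parabolic flow preserves a time-dependent form of this condition, with no supermodularity required of $u$. A threshold trajectory, in the sense of \cite{NST}, then yields a solution $v$ related in this way to any two given solutions. In the second step, the FKG inequality \cite{FKG,Preston,KR} gives a sign to the terms of the Pohozaev identity. The transfer of correlation inequalities to Schr\"odinger semigroups by discretizing paths is classical; see \cite{Simon}.

Section \ref{S2} deals with existence, symmetry and Pohozaev identities. In Section \ref{S3} we construct the comparison solution and compare it with an arbitrary solution. Section \ref{S4} treats nondegeneracy, and the theorems are proved in Section \ref{S5}. The correlation inequalities and a perturbation lemma are collected in the Appendix.

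\section{Existence, symmetry and Pohozaev identities}\label{S2}

From now on we assume (V1)--(V3), $1<p<2^*-1$ and $\lambda>-\lambda_1$. Integrals are over $\Omega$, and $\la\cdot,\cdot\ra$ denotes both the $L^2$ product and the duality of $X^*$ and $X$. Put
\[
H=-\Delta+V+\lambda,\qquad \|f\|^2=\la Hf,f\ra,\qquad I(f)=\frac12\|f\|^2-\frac1{p+1}\int|f|^{p+1}.
\]
The norm $\|\cdot\|$ is equivalent to the natural norm of $X$. A solution $u$ of \eqref{P} satisfies $I(u)=\frac{p-1}{2(p+1)}\int u^{p+1}$, and $\|u\|_{p+1}\ge c_0>0$ by the Sobolev inequality. By elliptic regularity, $u\in C^1(\Omega)\cap C(\overline\Omega)$ and $u\to0$ at infinity. Any two solutions satisfy
\begin{equation}\label{orth}
\int uv\,(u^{p-1}-v^{p-1})=0 .
\end{equation}
Hence $u\le v$ implies $u=v$.

For a solution $u$ set
\[
H_u=H-u^{p-1},\qquad L_u=H-pu^{p-1}.
\]
The essential spectra of these operators lie in $[\lambda+\lambda_1,\infty)$. We have $H_u\ge0$, $\ker H_u=\R u$ and $L_uu=-(p-1)u^p$. So $L_u$ has a principal eigenvalue $\mu_1(u)<0$, with an eigenfunction $\psi_u>0$ normalized in $L^2$.

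We will use the following standard inequality. If $q$ is bounded and $y>0$ satisfies $(H-q)y\ge0$ in a connected open set $\Sigma\subset\Omega$, then
\begin{equation}\label{picone}
\la(H-q)f,f\ra\ge\int_\Sigma y^2|\nabla(f/y)|^2\qquad\text{for }f\in X\cap H^1_0(\Sigma).
\end{equation}

Let $\D$ be the set of $f\in X$ such that $(1+|x|)^m(|f|+|\nabla f|+|D^2f|)\in L^2$ for all $m$. It contains each solution $u$, each eigenfunction of $L_u$ with nonpositive eigenvalue, and each solution $z\in X$ of $L_uz=-u$. Indeed, testing the equation with $e^{2\e\min\{|x|,R\}}f$ gives exponential decay in $X$. The potential grows at most polynomially by (V2), and the $H^2$ estimate on convex domains \cite{Grisvard} applies.

Finally, let $\K$ be the set of positive, bounded, continuous, decreasing and log-supermodular functions in $L^2(\Omega)$. Two elementary facts will be used repeatedly.
\begin{itemize}
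\item A convex nondecreasing function of a decreasing supermodular function is decreasing and supermodular. In particular, positive powers of elements of $\K$ are supermodular.
\item Monotonicity and log-supermodularity pass to a.e.\ limits when the limit is continuous.
\end{itemize}

\begin{Lem}\label{compact}
Let $(f_n)$ be bounded in $X$. In case (b), assume that $f_n\ge0$ is radially nonincreasing in $x^1$. Then $(f_n)$ is precompact in $L^s$ for $2<s<2^*$. In particular, a ground state exists.
\end{Lem}

\begin{proof}
We have $\sup_n\|f_n\|_{L^2(B_1(y))}\to0$ as $|y|\to\infty$. In the confined directions this follows from the growth of $V$. In the free block it follows from $\|f_n(x^1,\cdot)\|_2^2\le C|x^1|^{-n_1}$. By interpolation the same holds for the $L^s$ norm. Summing the Sobolev inequality over unit balls as in \cite{Lions}, we see that the $L^s$ tails of $f_n$ are uniformly small, which gives compactness. A ground state is obtained by minimization, after Schwarz symmetrization in $x^1$ in case (b).
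\end{proof}

\begin{Pro}\label{sym}
After a translation in the free block, every solution $u$ is block-radial, and $\partial_{r_i}u<0$ wherever $r_i>0$.
\end{Pro}

\begin{proof}
We use moving planes \cite{GNN}. Let $e$ be a unit vector in the $i$-th block. Let $a\in(0,R_i)$, or $a\in\R$ if the block is free. Denote by $\sigma$ the reflection in $\{x\cdot e=a\}$, and put $\Sigma_a=\Omega\cap\{x\cdot e>a\}$ and $w_a=u\circ\sigma-u$. In $\Sigma_a$,
\begin{equation}\label{mp}
Hw_a=c_aw_a+(V-V\circ\sigma)\,u\circ\sigma\ge c_aw_a,\qquad c_a=\frac{(u\circ\sigma)^p-u^p}{u\circ\sigma-u}.
\end{equation}
On $Z_a=\Sigma_a\cap\{w_a<0\}$ we have $c_a\le pu^{p-1}$. Testing with $w_a^-$ gives
\[
\|w_a^-\|^2\le C\|u\|_{L^{p+1}(Z_a)}^{p-1}\|w_a^-\|^2 .
\]
Thus $w_a\ge0$ whenever $\int_{Z_a}u^{p+1}$ is small. This is the case for $a$ close to $R_i$, and for $a$ close to any $a_0$ with $w_{a_0}>0$ in $\Sigma_{a_0}$. By the strong maximum principle, the plane can be moved as long as $w_a\not\equiv0$.

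If the block is not free, then $w_a\equiv0$ is impossible for $a>0$. For $R_i<\infty$ it contradicts the boundary condition. For $R_i=\infty$ it forces $V=V\circ\sigma$, so that $V$ is periodic along $e$, contrary to (V3). If the block is free, the plane stops at a plane of symmetry because $u\in L^2$. All such planes pass through the origin once $\int x^1u^2=0$.

In all cases $w_a>0$ for $a>0$. This gives the symmetry, and Hopf's lemma gives the strict sign of the derivative.
\end{proof}

We always normalize solutions in this way.

\begin{Pro}\label{super}
If $p\ge2$, every solution belongs to $\K$.
\end{Pro}

\begin{proof}
We first show that $u$ is supermodular. Keep the notation above, with $a>0$. Let $\sigma'$ be the reflection in $\{x\cdot e'=b\}$, where $e'$ is a unit vector in another block $j$ and $0<b<R_j$. On $\Sigma=\Sigma_a\cap\{x\cdot e'>b\}$ set
\[
u_1=u\circ\sigma,\qquad u_2=u\circ\sigma',\qquad u_3=u\circ\sigma\sigma',
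\]
and define $V_1,V_2,V_3$ likewise. Then $u\le u_1,u_2\le u_3$. Put $\tilde u=u_1+u_2-u_3\le\min\{u_1,u_2\}$ and $z=\tilde u-u$. We have $z\le0$ on $\partial\Sigma$, and
\[
Hz=u_1^p+u_2^p-u_3^p-u^p+(V-V_1)u_1+(V-V_2)u_2-(V-V_3)u_3 .
\]
By (V1), $V-V_1\ge0$, $V-V_2\ge0$, and their sum is at most $V-V_3$. So the last three terms have a nonpositive sum. Where $z>0$, convexity of $t^p$ gives
\[
Hz\le\tilde u^p-u^p\le c_az .
\]
Extend $z^+$ by zero to $\Sigma_a$. Then $\la(H-c_a)z^+,z^+\ra\le0$. By \eqref{mp} and \eqref{picone}, $z^+$ is a multiple of $w_a$. Since it vanishes on $\Sigma_a\setminus\Sigma$, it is zero.

As $a$ and $b$ are arbitrary, $u$ is supermodular in each pair $(r_i,r_j)$, and hence supermodular. Since $p\ge2$, so is $u^{p-1}$. Lemma \ref{eig}, applied to $H_u$, gives $u\in\K$.
\end{proof}

For $f,g\in\D$ define
\[
\P(f,g)=\int Wfg+\int_{\partial\Omega}\partial_\nu f\,\partial_\nu g\;x\cdot\nu,\qquad W=2\lambda+2V+x\cdot\nabla V,
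\]
and put
\[
\delta=\frac{2N}{p+1}-N+2>0 .
\]

\begin{Lem}\label{poh}
If $u$ is a solution and $z\in\D$, then
\begin{equation}\label{poh1}
\P(u,u)=\delta\int u^{p+1},\qquad \P(u,z)=-\Big\la L_uz,\ \tfrac2{p-1}u+x\cdot\nabla u\Big\ra .
\end{equation}
Moreover, there are bounded increasing functions $F_n$ such that
\begin{equation}\label{Fn}
\int F_nfg\to\P(f,g)\qquad\text{for all }f,g\in\D .
\end{equation}
\end{Lem}

\begin{proof}
Rellich's identity reads
\[
\la Hf,x\cdot\nabla g\ra+\la Hg,x\cdot\nabla f\ra=(2-N)\la Hf,g\ra-\P(f,g).
\]
Taking $f=g=u$ gives the first formula in \eqref{poh1}. For the second, take $f=u$ and $g=z$, and use
\[
\int x\cdot\nabla(u^pz)=-N\int u^pz,\qquad \la L_uz,u\ra=-(p-1)\int u^pz .
\]

Set $F_n=\min\{W,n\}+B_n$, where $B_n=\sum_{R_i<\infty}3R_in^3\mathbf 1_{\{r_i>R_i-1/n\}}$. These functions are increasing by (V2). At distance $t$ from the face $r_i=R_i$,
\[
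f=-t\,\partial_\nu f+O\big(t^{3/2}\|\partial_{r_i}^2f\|_{L^2(R_i-t,R_i)}\big).
\]
Hence $\int B_nfg$ tends to the boundary term of $\P(f,g)$.
\end{proof}

\section{Comparison of solutions}\label{S3}

If $v\in\K$ is a solution, Lemma \ref{eig} shows that $\psi_v\in\K$ and that $\psi_v/v$ is decreasing. For two solutions $u,v$ we write
\[
v\preceq u\qquad\text{if }\ v\in\K\ \text{ and }\ \frac{u-v}{\psi_v}\ \text{ is decreasing}.
\]
We do not claim, and will not need, that this relation is transitive.

If $\Phi$ is convex on $\R$ and $\Phi(0)=0$, then $\Phi(\xi g)/\xi$ is nondecreasing in $\xi>0$ for each fixed $g\in\R$. If $\Phi$ is also nondecreasing, it follows that for block-radial functions $\xi,g$,
\begin{equation}\label{convex}
\xi>0\text{ and }g\text{ decreasing}\quad\Longrightarrow\quad\Phi(\xi g)/\xi\ \text{ decreasing}.
\end{equation}

\subsection{Construction of a comparison solution}

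For $0\le f\in X\cap L^\infty$ consider
\begin{equation}\label{flow}
U_t+HU=U^p,\qquad U(0)=f .
\end{equation}
By the contraction principle, \eqref{flow} has a unique maximal solution in $X\cap L^\infty$, which is global if it stays bounded. It depends continuously on $f$, obeys the comparison principle, and satisfies $\frac{\mathrm d}{\mathrm dt}I(U)=-\|U_t\|_2^2$. Let $\chi$ solve
\[
\chi_t+H\chi=pU^{p-1}\chi,\qquad\chi(0)=f .
\]
The next lemma is our substitute for counting intersections.

\begin{Lem}\label{order}
Let $f\in\K\cap X$. Then $U(t),\chi(t)\in\K$, and $\chi(t)/U(t)$ is decreasing. If $u$ is a solution of \eqref{P} such that $u/f$ is decreasing, then
\[
g(t)=\frac{u-U(t)}{\chi(t)}
\]
is decreasing for every $t$ in the interval of existence.
\end{Lem}

\begin{proof}
We work on a compact interval $[0,T]$. Put $U^0=0$, and let $U^{j+1}$ solve $\partial_tU^{j+1}+HU^{j+1}=(U^j)^{p-1}U^{j+1}$ with initial value $f$. By Lemma \ref{prop}(i) and induction, $U^j(t)\in\K$ for $j\ge1$. The sequence increases to $U$, so $U(t)\in\K$. Lemma \ref{prop} now shows that $\chi(t)\in\K$ and that $\xi=\chi/U$ is decreasing.

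Since $u/f\le u(0)/f(0)$, linear comparison gives $U\le\chi\le CU$ and $u\le C\chi$ on $[0,T]$. Thus $\xi$ and $g$ are bounded. The difference $w=u-U=U\xi g$ solves
\[
w_t+Hw-pU^{p-1}w=U^p\,\Phi(\xi g),\qquad\Phi(z)=(1+z)_+^p-1-pz .
\]
We may replace $\Phi$ by its tangent line to the right of a large number. Then $\Phi$ is convex, nonnegative and Lipschitz, with $\Phi(0)=0$ and $\Phi'\ge-p$.

Let $S(t,s)$ be the propagator of $\partial_t+H-pU^{p-1}$, and set
\[
M(t,s)G=\frac{S(t,s)(\chi(s)G)}{\chi(t)} .
\]
By Lemma \ref{prop}(ii), $M(t,s)$ is a contraction of $L^\infty$ that preserves decreasing functions. With $\kappa=p\sup U^{p-1}$, Duhamel's formula gives
\[
g(t)=e^{-\kappa t}M(t,0)g(0)+\int_0^te^{-\kappa(t-s)}M(t,s)\Big[\kappa g+U^{p-1}\frac{\Phi(\xi g)}{\xi}\Big](s)\d s .
\]
The bracket is Lipschitz in $g$, and it is nondecreasing in each of $g$, $\xi$ and $U$. Hence it is a decreasing function of $r$ whenever $g$ is. Since $g(0)=u/f-1$ is decreasing, all Picard iterates starting from $0$ are decreasing. They converge uniformly to $g$.
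\end{proof}

\begin{Pro}\label{threshold}
Let $\varphi\in\K\cap X$, and suppose that $u/\varphi$ is decreasing for at least one solution $u$. Then there is $s_*>0$ such that the solution $U$ of \eqref{flow} with $f=s_*\varphi$ is global, and $U(t_n)$ converges in $X$ to a solution $v\in\K$ along some sequence $t_n\to\infty$. For every solution $u$ with $u/\varphi$ decreasing,
\[
U\le u(0),\qquad s_*\le u(0)/\varphi(0),\qquad v\preceq u .
\]
\end{Pro}

\begin{proof}
\textbf{Step 1.} Choose $\eta>0$ so small that $\|f\|\le\eta$ implies $I(f)\ge\|f\|^2/4$ and $\|f\|_{p+1}<c_0$. The open set
\[
\mathcal O=\{f\in X:\|f\|<\eta,\ I(f)<\eta^2/4\}
\]
is forward invariant for \eqref{flow}. Let $U_s$ be the trajectory starting from $s\varphi$, and let $\mathcal A$ be the set of $s>0$ for which $U_s$ enters $\mathcal O$. This set is open and contains all small $s$.

Let $u/\varphi$ be decreasing. If $U_s(t,0)\ge u(0)$ at some time, then $U_s(t)\ge u$ by Lemma \ref{order}. By comparison this persists at later times, so $s\notin\mathcal A$. Therefore, for $s\in\mathcal A$ and all $t$,
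\[
\max U_s(t)=U_s(t,0)<u(0),\qquad I(U_s(t))\ge0 .
\]
Put $s_*=\sup\{s:(0,s)\subset\mathcal A\}$. Then $s_*\le u(0)/\varphi(0)$ and $s_*\notin\mathcal A$. By continuous dependence, $U=U_{s_*}$ satisfies $U\le u(0)$ and $I(U)\ge0$. Hence it is global. Since it never enters $\mathcal O$, the norm $\|U(t)\|$ is bounded away from zero.

\textbf{Step 2.} We have $\int_0^\infty\|U_t\|_2^2\d t<\infty$. Choose $t_n\to\infty$ with $U_t(t_n)\to0$ in $L^2$. The identity
\[
\tfrac{p-1}2\|U\|^2=(p+1)I(U)+\la U_t,U\ra
\]
shows that $U(t_n)$ is bounded in $X$. By Lemma \ref{compact} and $U=H^{-1}(U^p-U_t)$, a subsequence converges in $X$ to a solution $v$, and $v\in\K$. Moreover, $U(t_n+t)\to v$ in $L^2$, uniformly for $t$ in bounded intervals. None of these choices depends on $u$.

\textbf{Step 3.} The maximum of $\chi(t)$ is $\chi(t,0)$, and it grows at a bounded exponential rate. The parabolic Harnack inequality gives $\chi(t-1,0)\le C\chi(t,0)$ for $t\ge2$. So $\chi/\chi(t_n,0)$ is uniformly bounded on $[t_n-1,t_n]\times\Omega$. By interior estimates, along a subsequence,
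\[
\chi(t_n)/\chi(t_n,0)\to\chi_0\quad\text{locally uniformly},\qquad\chi_0\ge0,\quad\chi_0(0)=1 .
\]
The convergence also holds in $L^2$. Indeed, $\chi/U$ is decreasing, so these functions are dominated by $U(t_n)/U(t_n,0)$.

The potentials $pU(t_n+t)^{p-1}$ are bounded and converge in measure to $pv^{p-1}$. By Duhamel's formula, for each $T>0$,
\[
\chi(t_n+T)/\chi(t_n,0)\to e^{-TL_v}\chi_0\quad\text{in }L^2 .
\]
Lemma \ref{order} then shows that $(u-v)/e^{-TL_v}\chi_0$ is decreasing. As $T\to\infty$,
\[
e^{T\mu_1(v)}e^{-TL_v}\chi_0\to\la\chi_0,\psi_v\ra\psi_v,\qquad\la\chi_0,\psi_v\ra>0 .
\]
Hence $v\preceq u$.
\end{proof}

\begin{Cor}\label{common}
For any two solutions $u_1,u_2$ there is a solution $v$ with $v\preceq u_1$ and $v\preceq u_2$. In case (a) we may take $v$ with $I(v)\le\max_{s>0}I(s\varphi_1)$, where $\varphi_1$ is the principal eigenfunction of $-\Delta+V$.
\end{Cor}

\begin{proof}
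In case (a), Lemma \ref{eig} shows that $\varphi_1\in\K$ and that $u_j/\varphi_1$ is decreasing. Apply Proposition \ref{threshold} with $\varphi=\varphi_1$.

In case (b), let $q=\e\prod_i\theta(r_i)$, where $\theta\ge0$ is smooth, nonincreasing, equal to $1$ near $0$, and supported in a small interval. Then $q$ is decreasing and supermodular. By Proposition \ref{sym}, $u_j^{p-1}-q$ is decreasing for $j=1,2$ if $\e>0$ is small.

Since $n_1\le2$, there are cutoff functions of $x^1$, equal to $1$ on the support of $q$, whose Dirichlet integrals tend to zero. Multiplying them by the principal eigenfunction in the remaining variables shows that $\inf\sigma(H-q)<\inf\sigma(H)$. Thus $H-q$ has a principal eigenfunction $\varphi$. By Lemma \ref{eig}, it satisfies the hypotheses of Proposition \ref{threshold} for both $u_1$ and $u_2$.
\end{proof}

\subsection{Consequences of the Pohozaev identity}

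Denote by $\Lambda$ the set of pairs $(\lambda,p)$, with $\lambda>-\lambda_1$ and $1<p<2^*-1$, that satisfy (i) or (ii) of Theorem \ref{T1}. This set is connected.

\begin{Pro}\label{energy}
Let $(\lambda,p)\in\Lambda$, and let $v\in\K$ be a solution. Then $\P(v,\psi_v)>0$. If $v\preceq u$ and $u\ne v$, then $I(u)<I(v)$.
\end{Pro}

\begin{proof}
Write $\psi=\psi_v$ and $\xi=\psi/v$. If $\lambda\ge0$, both terms of $\P(v,\psi)$ are nonnegative. At least one is positive, by (V3) and Hopf's lemma. If $p\le1+4/N$, then \eqref{poh1} gives
\[
\P(v,\psi)\ge|\mu_1(v)|\int\psi\Big(\frac N2v+x\cdot\nabla v\Big)=-\frac{|\mu_1(v)|}2\int v^2\,x\cdot\nabla\xi>0,
\]
because $\xi$ is decreasing and not constant.

Put $c=\P(v,\psi)/\int v^p\psi>0$. Apply Lemma \ref{fkg} with weight $v^2$ to the decreasing function $\xi$ and the increasing function $F_n-\delta v^{p-1}$. By \eqref{poh1} and \eqref{Fn}, the mean of the latter tends to zero. We obtain $\P(v,\psi)\le\delta\int v^p\psi$, that is,
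\[
0<c\le\delta .
\]

Now let $g=(u-v)/\psi$. By \eqref{convex} with $\Phi(z)=(1+z)_+^2-1$, the function $(u^2-v^2)/(v\psi)=\Phi(\xi g)/\xi$ is decreasing. The function $F_n-cv^{p-1}$ is increasing, and its mean with respect to $v\psi$ tends to zero by the choice of $c$. Lemma \ref{fkg} with weight $v\psi$ gives
\[
\P(u,u)-\P(v,v)\le c\int v^{p-1}(u^2-v^2).
\]
Since $\int v^{p-1}u^2=\int u^{p+1}-\la H_vu,u\ra$, this and \eqref{poh1} yield
\[
(\delta-c)\Big(\int u^{p+1}-\int v^{p+1}\Big)\le-c\,\la H_vu,u\ra .
\]
If $u\ne v$, then $u$ is not a multiple of $v$, so the right side is negative. Hence $\int u^{p+1}<\int v^{p+1}$.
\end{proof}

For a solution $v\in\K$ and a bounded increasing function $F$, set
\[
F^t=\frac{e^{-tH_v}(vF)}v,\qquad\overline F_v=\frac{\int v^2F}{\int v^2}.
\]
By Lemma \ref{prop}(ii), $F^t$ is bounded and increasing. Also, $vF^t\to\overline F_vv$ in $L^2$ as $t\to\infty$. Differentiating $\la f,vF^t\ra$ in $t$, we obtain for $f\in\D$
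\begin{equation}\label{semi}
\int vfF-\overline F_v\int vf=\int_0^\infty\la H_vf,vF^t\ra\d t .
\end{equation}

\begin{Pro}\label{ptwo}
If $p\ge2$ and $v\preceq u$, then $u=v$.
\end{Pro}

\begin{proof}
By Proposition \ref{super}, $u\in\K$. Let $\psi,\xi,g$ be as in the previous proof, and let $\Phi(z)=(1+z)_+^{p-1}-1$, which is convex. Then
\[
uv(u^{p-1}-v^{p-1})=uv^{p-1}\psi\cdot\frac{\Phi(\xi g)}{\xi}.
\]
The first factor is log-supermodular, and the second is decreasing by \eqref{convex}. The integral of the product is zero by \eqref{orth}. Lemma \ref{fkg} therefore gives
\[
\int uv(u^{p-1}-v^{p-1})G\le0\qquad\text{for all bounded increasing }G .
\]
Now $H_vu=(u^{p-1}-v^{p-1})u$ and $H_uv=-(u^{p-1}-v^{p-1})v$. Apply \eqref{semi} once with $f=u$, and once with the roles of $u$ and $v$ exchanged. For every bounded increasing $F$ we get
\[
\overline F_u\int uv\le\int uvF\le\overline F_v\int uv .
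\]
Take $F=F_n-\delta v^{p-1}$ and let $n\to\infty$. Then $\overline F_v\to0$, so
\[
0\ge\P(u,u)-\delta\int v^{p-1}u^2=\delta\,\la H_vu,u\ra .
\]
Since $\delta>0$, $u$ is a multiple of $v$. Hence $u=v$.
\end{proof}

\section{Nondegeneracy}\label{S4}

\subsection{Nondegeneracy among block-radial functions}

For a solution $v$, let $\mu_2(v)$ be the bottom of the spectrum of $L_v$ on the block-radial functions orthogonal to $\psi_v$.

\begin{Pro}\label{nondeg}
Let $v\in\K$ be a solution. Then $\mu_2(v)\ne0$. If $(\lambda,p)\in\Lambda$, then $\mu_2(v)>0$.
\end{Pro}

\begin{proof}
Write $L=L_v$, $\psi=\psi_v$ and $\mu_2=\mu_2(v)$. We may assume $\mu_2\le0$, so that $\mu_2$ is an isolated eigenvalue.

\textbf{Step 1.} We find an eigenfunction $\zeta$ for $\mu_2$ such that $\zeta/\psi$ is increasing. The functions $\psi G$, with $G$ bounded and increasing, span a dense subspace of the block-radial functions in $L^2$. So one of them has a nonzero projection $\zeta$ on the eigenspace. Subtracting a constant from $G$, we may assume $\psi G\perp\psi$. Then
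\[
\zeta=\lim_{t\to\infty}e^{t\mu_2}e^{-tL}(\psi G),
\]
and $\zeta/\psi$ is increasing by Lemma \ref{prop}(ii). It is not constant, since $\zeta\perp\psi$. We normalize $\|\zeta\|_2=1$.

\textbf{Step 2.} Suppose $\mu_2=0$. Then $\int v^p\zeta=0$, and $\P(v,\zeta)=0$ by \eqref{poh1}. Moreover, $H_v\zeta=(p-1)v^{p-1}\zeta$. For bounded increasing $F$, \eqref{semi} gives
\[
\Gamma(F):=\int v\zeta F-\overline F_v\int v\zeta=(p-1)\int_0^\infty\!\!\int v^p\zeta F^t\d x\d t .
\]
By Lemma \ref{fkg} with weight $v^p\psi$, the inner integral is nonnegative. For $F=-v^{p-1}$ it is positive at $t=0$, by the strict form of that lemma, and it is continuous in $t$. Hence
\[
\Gamma(F_n-\delta v^{p-1})\ge\delta\,\Gamma(-v^{p-1})>0 .
\]
But \eqref{poh1} and \eqref{Fn} show that the left side tends to $\P(v,\zeta)-\delta\int v^p\zeta=0$. This is a contradiction.

\textbf{Step 3.} Suppose $\mu_2<0$ and $(\lambda,p)\in\Lambda$. The strict form of Lemma \ref{fkg} with weight $v\psi$ gives
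\[
\la v,\psi\ra\la v^p,\zeta\ra<\la v,\zeta\ra\la v^p,\psi\ra .
\]
So no nonzero element of the plane $Y=\operatorname{span}\{v,v^p\}$ is orthogonal to both $\psi$ and $\zeta$. By the spectral theorem,
\[
\la Le^{-TL}f,e^{-TL}f\ra\le\mu_2\big(\la f,\psi\ra^2+\la f,\zeta\ra^2\big)+\frac{\|f\|_2^2}{2T}.
\]
Fix $T$ so large that this quadratic form is negative definite on $Y$.

For small $\e>0$ put
\[
\varphi_\e=e^{-\e H}v=v-\int_0^\e e^{-tH}v^p\d t .
\]
By Lemma \ref{prop}, $\varphi_\e\in\K\cap X$ and $v/\varphi_\e$ is decreasing. Proposition \ref{threshold} gives a number $s_\e$, a trajectory $U\le v(0)$ starting from $s_\e\varphi_\e$, and a limit solution $v_\e\preceq v$. By Proposition \ref{energy},
\begin{equation}\label{lower}
I(U(T))\ge I(v_\e)\ge I(v).
\end{equation}
We have $s_\e\le v(0)/\varphi_\e(0)=1+O(\e)$. Also $s_\e\ge1$. Otherwise $s_\e v$ would be a supersolution above $U(0)$, and $v_\e\le s_\e v$ would contradict \eqref{orth}.

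Thus $w=U-v$ satisfies $\|w(0)\|_\infty=O(\e)$ and
\[
w(0)=\e(\alpha_\e v-v^p)+o(\e)\quad\text{in }L^2,\qquad\alpha_\e=\frac{s_\e-1}\e=O(1).
\]
By Gronwall's inequality, $\|w\|_2+\|w\|_\infty=O(\e)$ on $[0,T]$. Hence $U^p-v^p-pv^{p-1}w=o(\e)$ in $L^2$, uniformly on $[0,T]$. Since $\|e^{-tL}\|_{L^2\to X}\le Ct^{-1/2}$ for $0<t\le T$, Duhamel's formula gives
\[
w(T)=\e\,e^{-TL}(\alpha_\e v-v^p)+o(\e)\quad\text{in }X .
\]
Therefore, for small $\e$,
\[
I(U(T))=I(v)+\tfrac12\la Lw(T),w(T)\ra+o(\e^2)<I(v),
\]
which contradicts \eqref{lower}.
\end{proof}

\subsection{Nondegeneracy in $X$}

\begin{Lem}\label{odd}
Let $u$ be a solution and $L_u\zeta=0$, $\zeta\in X$. In case (b), assume that $\zeta$ is $L^2$-orthogonal to the derivatives of $u$ along the free block. Then $\zeta$ is block-radial.
\end{Lem}

\begin{proof}
The argument is standard; compare \cite{DGP,BO}. Let $e$ be a unit vector in the $i$-th block, and let $\zeta_e$ be the odd part of $\zeta$ with respect to $\{x\cdot e=0\}$. In $\Sigma_0=\Omega\cap\{x\cdot e>0\}$ the function $y=-\partial_eu$ is positive, and $L_uy=u\,\partial_eV\ge0$. By \eqref{picone}, $\zeta_e=Cy$ for some constant $C$.

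Suppose $C\ne0$. Then $\partial_eV\equiv0$, and $y$ vanishes on $\partial\Omega$, which forces $R_i=\infty$ by Hopf's lemma. So the block is free, and orthogonality gives $C=0$ after all. Hence $\zeta$ is invariant under all reflections in each block.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S5}

For $\tau=(\lambda',p',\e)$ with $\e\ge0$, let $(P_\tau)$ denote problem \eqref{P} with frequency $\lambda'$, exponent $p'$ and potential $V+\e|x|^2$. For $\e>0$ this potential satisfies (V1), (V2) and (V3)(a). We first show that uniqueness passes to limits.

\begin{Lem}\label{closed}
Let $(\lambda,p)\in\Lambda$ and $\tau_n\to(\lambda,p,0)$. If each $(P_{\tau_n})$ has a unique solution, then so does \eqref{P}.
\end{Lem}

\begin{proof}
Let $u_1,u_2$ solve \eqref{P}, and take $v\preceq u_1,u_2$ from Corollary \ref{common}. By Proposition \ref{nondeg} and Lemma \ref{ift}, there are solutions $v_n$ of $(P_{\tau_n})$ converging to $v$ in $X$. By uniqueness, each $v_n$ is a ground state.

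Compare the quotient of $v_n$ with that of a fixed function in $C_0^\infty(\Omega)$, and let $n\to\infty$. This shows that $v$ is a ground state of \eqref{P}. Hence $I(u_j)\ge I(v)$, and Proposition \ref{energy} gives $u_1=v=u_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Existence is given by Lemma \ref{compact}. If $p\ge2$, uniqueness follows from Corollary \ref{common} and Proposition \ref{ptwo}.

Next let $(\lambda,p)\in\Lambda$, and consider case (a). By Corollary \ref{common} and Proposition \ref{energy}, every solution satisfies
\begin{equation}\label{apriori}
I(u)\le\max_{s>0}I(s\varphi_1)=\frac{p-1}{2(p+1)}\bigg(\frac{(\lambda+\lambda_1)\|\varphi_1\|_2^2}{\|\varphi_1\|_{p+1}^2}\bigg)^{\frac{p+1}{p-1}}.
\end{equation}
Let $\Lambda_0\subset\Lambda$ be the set of parameters for which the solution is unique. By Lemma \ref{closed} it is relatively closed.

The set $\Lambda_0$ is also relatively open. Let $(\lambda,p)\in\Lambda_0$, with solution $v$. Then $v\in\K$ by Corollary \ref{common}, so $\mu_2(v)>0$. Take parameters in $\Lambda$ converging to $(\lambda,p)$, and any corresponding solutions. By \eqref{apriori} they are bounded in $X$, and by the Sobolev inequality they stay away from zero. By compactness they converge in $X$ to $v$. Lemma \ref{ift} then gives uniqueness for nearby parameters.

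To see that $\Lambda_0\ne\emptyset$, fix $p\le1+4/N$ and let $\lambda\downarrow-\lambda_1$. By \eqref{apriori}, all solutions are uniformly small in $L^{p+1}$. Suppose $u_1\ne u_2$ are solutions. Their difference $w$ changes sign by \eqref{orth}, and it solves $Hw=cw$ with $0\le c\le p\max\{u_1,u_2\}^{p-1}$. Choose a nonzero combination $f$ of $w^+$ and $w^-$ orthogonal to $\varphi_1$. The spectral gap of $-\Delta+V$ gives $\kappa>0$, independent of $\lambda$, such that
\[
\kappa\|f\|_{p+1}^2\le\la Hf,f\ra=\int cf^2=o(1)\|f\|_{p+1}^2 .
\]
This is impossible for $\lambda$ near $-\lambda_1$.

Since $\Lambda$ is connected, $\Lambda_0=\Lambda$. In case (b), apply this result to the potentials $V+\e|x|^2$, let $\e\to0$, and use Lemma \ref{closed}.

In all cases the unique solution $u$ is a ground state, and $u\in\K$ by Corollary \ref{common}. Minimality gives $\la L_uf,f\ra\ge0$ whenever $\int u^pf=0$, so $\mu_2(u)\ge0$. By Proposition \ref{nondeg}, $\mu_2(u)>0$. Lemma \ref{odd} now gives the description of the kernel.
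\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Theorem \ref{T1} and the implicit function theorem, $\lambda\mapsto u=u_\lambda$ is $C^1$ with values in $X$. Its derivative $z$ is block-radial and solves $L_uz=-u$. Write $\psi=\psi_u$. Since $\mu_2(u)>0$, for some constant $C$ we have
\[
z=C\psi-\int_0^\infty e^{-tL_u}\big(u-\la u,\psi\ra\psi\big)\d t .
\]
The function $u/\psi$ is increasing. By Lemma \ref{prop}(ii) and truncation, $z/\psi$ is decreasing. It is not constant, because $u$ is not a multiple of $\psi$.

Lemma \ref{fkg} with weight $u\psi$, together with \eqref{Fn}, gives
\begin{equation}\label{slope}
\P(u,z)\int u\psi\le\P(u,\psi)\int uz .
\end{equation}
Here $\P(u,\psi)>0$ by Proposition \ref{energy}, and \eqref{poh1} gives
\[
\P(u,z)=\Big(\frac2{p-1}-\frac N2\Big)\int u^2 .
\]
Thus $\int uz>0$ when $p<1+4/N$.

When $p=1+4/N$, apply Lemma \ref{fkg} separately to $W$ and to the functions $B_n$ from the proof of Lemma \ref{poh}. The inequality for $W$ is strict by the additional hypothesis. So \eqref{slope} is strict, and again $\int uz>0$.
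\end{proof}

\appendix
\section{Appendix}

We use the following facts from \cite[Sections 2--4]{KR}; see also \cite{FKG,Preston}. They concern a log-supermodular density $P\ge0$ with respect to a product measure on a product of intervals.
\begin{itemize}
\item[(K1)] Every marginal of $P$ is log-supermodular.
\item[(K2)] If $P=P(r,y)$ has a positive marginal in $r$, and $G(y)$ is bounded and increasing, then $\int GP\d y/\int P\d y$ is increasing in $r$.
\item[(K3)] If $\int P=1$, then $\int FGP\ge\int FP\int GP$ for bounded increasing $F,G$.
\end{itemize}
For block-radial functions, Lebesgue measure is a constant multiple of the product measure $\prod r_i^{n_i-1}\d r_i$, so these facts apply.

\begin{Lem}\label{fkg}
Let $m>0$ be integrable and log-supermodular on $\Omega$. Let $F,G$ be increasing, with $mF$, $mG$ and $mFG$ integrable. Then
\[
\int m\int mFG\ge\int mF\int mG .
\]
The inequality is strict if $G$ is not a.e.\ constant and $F\in C^1(Q)$ has positive partial derivatives.
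\end{Lem}

\begin{proof}
The inequality follows from (K3) by truncation. Suppose that equality holds and that $F$ has positive partial derivatives. For $\theta\in C_0^\infty(Q)$, both $F\pm\e\theta$ are increasing when $\e$ is small. Hence $\int m\int m\theta G=\int m\theta\int mG$ for all such $\theta$, and $G$ is constant.
\end{proof}

\begin{Lem}\label{prop}
Let $q,\tilde q$ be bounded, continuous, block-radial functions on $[0,T]\times\Omega$. Assume that each $q(t)$ is decreasing and supermodular. Let $S$ and $\tilde S$ be the propagators of $\partial_t+H-q$ and $\partial_t+H-\tilde q$ from time $0$ to time $T$, and let $f\in\K$. Then:
\begin{itemize}
\item[\rm(i)] $Sf\in\K$.
\item[\rm(ii)] If $G$ is bounded and increasing, then $S(fG)/Sf$ is increasing and lies between $\inf G$ and $\sup G$.
\item[\rm(iii)] If each $\tilde q(t)-q(t)$ is decreasing, then $\tilde Sf/Sf$ is decreasing.
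\end{itemize}
\end{Lem}

\begin{proof}
The heat kernel of $\R^n$ acts on radial functions through the kernel
\[
C_h\,e^{-(r^2+s^2)/4h}\,A_n(rs/2h),
\]
where $A_n(z)$ is the average of $e^{z\omega_1}$ over the unit sphere. The power series of $A_n$ has nonnegative coefficients, so $y\mapsto\log A_n(e^y)$ is convex. Hence the kernel is log-supermodular in $(r,s)$. So is the product $k_h(r,s)$ of these kernels over the blocks.

Let $h=T/l$, extend $f$ by zero, and define
\[
P(r^0,\dots,r^l)=f(r^l)\prod_{j=1}^lk_h(r^{j-1},r^j)\,e^{h[q(T-jh,r^j)-V(r^j)-\lambda]}\,\mathbf 1_\Omega(r^j).
\]
By (V1) and the product structure of $\Omega$, every factor is log-supermodular. Hence $P$ is log-supermodular.

By the Feynman--Kac formula \cite{Simon}, the integral of $PG(r^l)$ over $r^1,\dots,r^l$ converges pointwise to $S(fG)(r^0)$ as $l\to\infty$. Indeed, the Riemann sums converge along continuous paths, and almost surely a Brownian path that reaches $\partial\Omega$ leaves $\overline\Omega$ immediately.

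Thus $Sf$ is log-supermodular by (K1), and (ii) follows from (K2). For (iii), apply (K2) to the decreasing function $\exp\big(h\sum_j(\tilde q-q)(T-jh,r^j)\big)$.

To see that $Sf$ is decreasing, apply (K2) to the density $\prod_jk_h(r^{j-1},r^j)$, whose marginal in $r^0$ equals $1$. The remaining factors of $P$ are nonnegative and decreasing, and so is their product. Positivity, boundedness, continuity and square integrability of $Sf$ are standard.
\end{proof}

\begin{Lem}\label{eig}
Let $q,\tilde q$ be bounded, continuous and block-radial, with $q$ decreasing and supermodular. If $H-q$ has a principal eigenfunction $\varphi>0$, then $\varphi\in\K$. If, in addition, $\tilde q-q$ is decreasing and $H-\tilde q$ has a principal eigenfunction $\tilde\varphi>0$, then $\tilde\varphi/\varphi$ is decreasing.
\end{Lem}

\begin{proof}
After normalization, $e^{-t(H-q)}e^{-|x|^2}$ converges to $\varphi$ in $L^2$ as $t\to\infty$, and $e^{-t(H-\tilde q)}\varphi$ converges to $\tilde\varphi$. Apply Lemma \ref{prop}(i) and (iii), respectively.
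\end{proof}

\begin{Lem}\label{ift}
Let $v$ be a solution of \eqref{P} with $\mu_2(v)>0$. There is $\eta>0$ such that, for $\tau$ close to $\tau_0=(\lambda,p,0)$, problem $(P_\tau)$ has exactly one block-radial solution $v_\tau$ with $\|v_\tau-v\|\le\eta$. Moreover, $v_\tau\to v$ in $X$ as $\tau\to\tau_0$.
\end{Lem}

\begin{proof}
Let $X_r$ be the block-radial subspace of $X$, and put $H_\tau=-\Delta+V+\e|x|^2+\lambda'$. The operators $H_\tau^{-1}:X_r^*\to X_r$ are uniformly bounded and converge strongly to $H^{-1}$. Multiplication by $v^{p-1}$ is compact from $X_r$ to $X_r^*$, so $H_\tau^{-1}v^{p-1}\to H^{-1}v^{p-1}$ in operator norm.

Set $\mathcal F_\tau(f)=f-H_\tau^{-1}f_+^{p'}$. Then $\mathcal F_\tau(v)\to0$. The map $(f,p')\mapsto p'f_+^{p'-1}$ is continuous near $(v,p)$ with values in $L^{(p+1)/(p-1)}$. Therefore
\[
\mathcal F_\tau'(f)\to H^{-1}L_v\quad\text{in operator norm as }(f,\tau)\to(v,\tau_0).
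\]
The limit is invertible on $X_r$, because $\mu_1(v)<0<\mu_2(v)$. The contraction principle gives a unique zero of $\mathcal F_\tau$ near $v$, and this zero tends to $v$. It is positive by the maximum principle.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BCDT} D. Bartolucci, P. Cosentino, R. Dutta, P.-D. Thizy, Uniqueness of positive solutions of the planar Lane--Emden equation on bounded convex domains, arXiv:2612.01713.
\bibitem{BBJV} J. Bellazzini, N. Boussa\"{\i}d, L. Jeanjean, N. Visciglia, Existence and stability of standing waves for supercritical NLS with a partial confinement, Comm. Math. Phys. 353 (2017), 229--251.
\bibitem{BO} J. Byeon, Y. Oshita, Uniqueness of standing waves for nonlinear Schr\"odinger equations, Proc. Roy. Soc. Edinburgh Sect. A 138 (2008), 975--987.
\bibitem{CLPZZ} H.-G. Chen, P. Luo, S. Peng, F. Zhong, Y. Zhou, Uniqueness of positive solutions of the Lane--Emden equation in smooth convex planar domains, arXiv:2611.39692.
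\bibitem{DGP} L. Damascelli, M. Grossi, F. Pacella, Qualitative properties of positive solutions of semilinear elliptic equations in symmetric domains via the maximum principle, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999), 631--652.
\bibitem{Dancer} E. N. Dancer, The effect of domain shape on the number of positive solutions of certain nonlinear equations, J. Differential Equations 74 (1988), 120--156.
\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn, J. Ginibre, Correlation inequalities on some partially ordered sets, Comm. Math. Phys. 22 (1971), 89--103.
\bibitem{FO} R. Fukuizumi, M. Ohta, Stability of standing waves for nonlinear Schr\"odinger equations with potentials, Differential Integral Equations 16 (2003), 111--128.
\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, Symmetry and related properties via the maximum principle, Comm. Math. Phys. 68 (1979), 209--243.
\bibitem{GSS} M. Grillakis, J. Shatah, W. Strauss, Stability theory of solitary waves in the presence of symmetry I, J. Funct. Anal. 74 (1987), 160--197.
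\bibitem{Grisvard} P. Grisvard, Elliptic Problems in Nonsmooth Domains, Pitman, 1985.
\bibitem{Grossi} M. Grossi, A uniqueness result for a semilinear elliptic equation in symmetric domains, Adv. Differential Equations 5 (2000), 193--212.
\bibitem{GLW} Y. Guo, C.-S. Lin, J. Wei, Local uniqueness and refined spike profiles of ground states for two-dimensional attractive Bose--Einstein condensates, SIAM J. Math. Anal. 49 (2017), 3671--3715.
\bibitem{GS} Y. Guo, R. Seiringer, On the mass concentration for Bose--Einstein condensates with attractive interactions, Lett. Math. Phys. 104 (2014), 141--156.
\bibitem{HO1} M. Hirose, M. Ohta, Structure of positive radial solutions to scalar field equations with harmonic potential, J. Differential Equations 178 (2002), 519--540.
\bibitem{HO2} M. Hirose, M. Ohta, Uniqueness of positive solutions to scalar field equations with harmonic potential, Funkcial. Ekvac. 50 (2007), 67--100.
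\bibitem{HJ} Y. Hong, S. Jin, Uniqueness and orbital stability of standing waves for the nonlinear Schr\"odinger equation with a partial confinement, arXiv preprint.
\bibitem{KT} Y. Kabeya, K. Tanaka, Uniqueness of positive radial solutions of semilinear elliptic equations in $\R^N$ and S\'er\'e's non-degeneracy condition, Comm. Partial Differential Equations 24 (1999), 563--598.
\bibitem{KR} S. Karlin, Y. Rinott, Classes of orderings of measures and related correlation inequalities. I. Multivariate totally positive distributions, J. Multivariate Anal. 10 (1980), 467--498.
\bibitem{Kwong} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989), 243--266.
\bibitem{Lin} C.-S. Lin, Uniqueness of least energy solutions to a semilinear elliptic equation in $\R^2$, Manuscripta Math. 84 (1994), 13--19.
\bibitem{Lions} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 2, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 223--283.
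\bibitem{NST} W.-M. Ni, P. E. Sacks, J. Tavantzis, On the asymptotic behavior of solutions of certain quasilinear parabolic equations, J. Differential Equations 54 (1984), 97--120.
\bibitem{Preston} C. J. Preston, A generalization of the FKG inequalities, Comm. Math. Phys. 36 (1974), 233--241.
\bibitem{SW} N. Shioji, K. Watanabe, A generalized Poho\v zaev identity and uniqueness of positive radial solutions of $\Delta u+g(r)u+h(r)u^p=0$, J. Differential Equations 255 (2013), 4448--4475.
\bibitem{Simon} B. Simon, Functional Integration and Quantum Physics, Academic Press, 1979.
\bibitem{ZZ} C. Zhang, L. Zhang, Qualitative analysis on logarithmic Schr\"odinger equation with general potential, arXiv preprint, 2021.
\end{thebibliography}

\end{document}
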